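\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A cork theorem for diffeomorphisms]{A cork theorem for diffeomorphisms of simply-connected $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every exotic diffeomorphism of a compact simply-connected smooth $4$-manifold is smoothly isotopic to one supported in a compact contractible submanifold. One such submanifold serves for any finite collection of diffeomorphisms. This was previously known for diffeomorphisms which become trivial after a single stabilisation. We give applications to the structure of smooth families of $4$-manifolds, to the localisation of the Torelli group in topological balls, to the Perron-Quinn isotopy theorem and to the Dehn twist on $K3 \# K3$.
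\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism of a $4$-manifold is called {\em exotic} if it is topologically but not smoothly isotopic to the identity. The first examples were found by Ruberman \cite{rub}. Baraglia and Konno \cite{bk} obtained many more from a gluing formula, which computes the families Seiberg-Witten invariants of a family that splits as a fibrewise connected sum. Later examples include the Dehn twist on $K3 \# K3$, due to Kronheimer and Mrowka \cite{km}, and the diffeomorphisms of $S^4$ and $K3$ found by Kang, Park and Taniguchi \cite{kpt}. See \cite{kon} for a survey.

These examples come from quite different constructions, and one would like to know what an arbitrary exotic diffeomorphism looks like. For smooth structures the corresponding question is answered by the cork theorem of Curtis-Freedman-Hsiang-Stong \cite{cfhs} and Matveyev \cite{mat}: homeomorphic closed simply-connected $4$-manifolds differ by regluing a compact contractible submanifold. Krushkal, Mukherjee, Powell and Warren \cite{kmpw} proved an analogue for those diffeomorphisms which become isotopic to the identity after one connected sum with $S^2 \times S^2$. For a general exotic diffeomorphism they obtained a weaker conclusion, in which the support has the homotopy type of a wedge of $2$-spheres. Their hypothesis is a real restriction, since Lin \cite{lin} showed that the Dehn twist on $K3 \# K3$ does not satisfy it.

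In this paper we prove the cork theorem for diffeomorphisms with no restriction on the number of stabilisations.

Let $X$ be a compact simply-connected smooth $4$-manifold, possibly with boundary. Diffeomorphisms and isotopies are always the identity near the boundary. A diffeomorphism $f$ is {\em supported in} $C \subseteq X$ if it is the identity outside $C$. It is {\em stably isotopic to the identity} if $f \# id$ is smoothly isotopic to the identity on $X \#^n (S^2 \times S^2)$ for some $n$. Every exotic diffeomorphism of $X$ has this property, as we recall in Section \ref{sec:stable}. Our main result is the following.

\begin{theorem}[Cork theorem for diffeomorphisms]\label{thm:cork}
Let $X$ be a compact simply-connected smooth $4$-manifold and let $f_1, \dots , f_m$ be diffeomorphisms of $X$ which are stably isotopic to the identity. Then there is a compact contractible smooth $4$-manifold $C$ in the interior of $X$ such that each $f_a$ is smoothly isotopic to a diffeomorphism supported in $C$. Moreover $C$ has a handle decomposition with handles of index at most $2$.
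\end{theorem}

Suppose $X$ is closed. The {\em Torelli group} of $X$ is the group of smooth isotopy classes of orientation preserving diffeomorphisms acting trivially on homology. The theorem says that every finitely generated subgroup of the Torelli group comes from the mapping class group of a contractible submanifold. It has the following consequences, which are proved in Section \ref{sec:applications}.

\begin{corollary}\label{cor:families}
Let $X$ be closed and let $E_X \to B$ be a fibrewise oriented smooth family with fibre $X$, where $B$ is a circle or a compact connected surface with non-empty boundary. Suppose the monodromy acts trivially on $H^2(X , \mathbb{Z})$. Then there is a decomposition $X = Z \cup C$, with $C$ contractible, such that $E_X$ is obtained by gluing a family with fibre $C$ to the trivial family $Z \times B$ along $\partial C \times B$.
\end{corollary}

Thus every such family is a fibrewise sum, provided that the $3$-sphere in the setting of \cite{bk} is allowed to be a homology $3$-sphere. In \textsection \ref{sec:ball} we show that the support can also be placed inside a ball, if we do not ask for the ball to be smooth.

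\begin{theorem}\label{thm:ball}
Let $X$ be a closed simply-connected smooth $4$-manifold and let $f_1, \dots , f_m$ represent elements of its Torelli group. Then there is a locally flat topological $4$-ball $\Omega \subset X$ such that each $f_a$ is smoothly isotopic to a diffeomorphism supported in a compact subset of the interior of $\Omega$.
\end{theorem}

By the Alexander trick, this gives a new proof of the theorem of Perron and Quinn \cite{per,qui,gghkp} that such diffeomorphisms are topologically isotopic to the identity. In \textsection \ref{sec:dehn} we treat the basic example not covered by \cite{kmpw}.

\begin{corollary}\label{cor:dehn}
The Dehn twist along the neck of $K3 \# K3$ is smoothly isotopic to a diffeomorphism supported in a compact contractible submanifold. It is also smoothly isotopic to a diffeomorphism with compact support in an open subset which is homeomorphic, but not diffeomorphic, to $\mathbb{R}^4$.
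\end{corollary}

Let us indicate the idea of the proof. A stable isotopy moves one system of spheres $B_1, \dots , B_n$ past a dual system $A_1, \dots , A_n$. Halfway through, the excess intersections are paired by two systems of Whitney discs: $F$, which leads back to the start, and $W$, which leads on to the end. Following Quinn \cite{qui} and Krushkal-Mukherjee-Powell-Warren \cite{kmpw}, one can localise the diffeomorphism near the union of the spheres and the discs. The difficulty is that for $i \neq j$ both systems pair {\em all} the points of $A_i \cap B_j$. The discs therefore close up into $2$-cycles, and these are the $2$-spheres which remain in \cite{kmpw}.

However, to identify the manifolds obtained by surgery on the two systems of spheres, it is enough that the pattern of intersections be triangular. The new point is to use opposite triangles at the two ends of the isotopy. We keep only the discs of $F$ with $i \ge j$ and the discs of $W$ with $i \le j$. No pair with $i \neq j$ is then used twice, and the $2$-cycles never appear.

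The other ingredients are known. The treatment of the pairs with $i = j$ is a version of Quinn's arc condition \cite{qui}, which is also used in \cite{kmpw}. The passage from a free fundamental group to a trivial one is the handle trading argument of \cite{cfhs,mat,kir}, and the use of finger moves to simplify a complement is due to Casson \cite{cas}. We include the arguments in the form that we need.

The paper is organised as follows. Section \ref{sec:stable} recalls stable isotopy and Whitney systems. In Section \ref{sec:setup} we state a localisation theorem and deduce Theorem \ref{thm:cork} from it. Sections \ref{sec:step1}--\ref{sec:completion} prove the localisation theorem, the main step being Section \ref{sec:triangular}. Section \ref{sec:applications} contains the applications.

\section{Stable isotopies and Whitney systems}\label{sec:stable}

Throughout, $X$ is a compact simply-connected smooth $4$-manifold, and isotopies are smooth unless we say otherwise. Let $f$ be an orientation preserving diffeomorphism of $X$. After an isotopy we may assume that $f$ is the identity on disjoint balls $D_1, \dots , D_n$ in the interior of $X$. Replace each $D_i$ by a copy $N_i$ of $S^2 \times S^2$ with an open ball removed. This gives
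\[
V = X \#^n (S^2 \times S^2)
\]
and a diffeomorphism $\tilde f = f \# id$ of $V$ which is the identity on each $N_i$. We say that $f$ is stably isotopic to the identity if these choices can be made so that $\tilde f$ is isotopic to the identity.

\begin{theorem}[Kreck \cite{kre}, Quinn \cite{qui}; see also \cite{gghkp}]\label{thm:stable}
If $X$ is closed and $f$ is an orientation preserving diffeomorphism acting trivially on $H_2(X , \mathbb{Z})$, then $f$ is stably isotopic to the identity.
\end{theorem}

If $X$ has boundary, a diffeomorphism which is topologically isotopic to the identity is again stably isotopic to the identity, by Orson and Powell \cite{op}. These two results are needed only to verify the hypothesis of Theorem \ref{thm:cork}.

\subsection{The two systems of spheres}\label{sec:spheres}

Let $A_i = S^2 \times \{ pt \}$ and $B_i = \{ pt \} \times S^2$ be the usual spheres in $N_i$, and put $A = \bigcup_i A_i$, $B = \bigcup_i B_i$. The space $N_i \setminus (A_i \cup B_i)$ is an open collar on $\partial N_i$. In particular $V \setminus (A \cup B)$ is simply-connected.

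Each of $N_i \setminus A_i$ and $N_i \setminus B_i$ is diffeomorphic to the complement of a circle in $D_i$, by a diffeomorphism which is the identity near the boundary. Fix such diffeomorphisms. For $0 \le k \le n$, set
\[
\Sigma_k = B_1 \cup \dots \cup B_k \cup A_{k+1} \cup \dots \cup A_n.
\]
We obtain open embeddings $J_k : V \setminus \Sigma_k \to X$ which are the identity outside the $N_i$. They identify $X$ with the result of surgery on $\Sigma_k$. Write $J_A = J_0$ and $J_B = J_n$. Note that $J_{k-1}$ and $J_k$ agree outside $N_k$, and that
\begin{equation}\label{equ:jf}
J_B \circ \tilde f = f \circ J_B.
\end{equation}

Call a diffeomorphism $\varphi$ of $V$ {\em regular} if $\varphi(B)$ is transverse to $A$. Write $\varphi \sim \varphi'$ if $\varphi$ and $\varphi'$ are joined by a path of regular diffeomorphisms. The number of points in $A_i \cap \varphi(B_j)$ is constant along such a path.

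We will use the isotopy extension theorem in the following form. If a finite union of embedded spheres moves through positions in which its only singularities are transverse double points, then the motion of the spheres, as subsets, is induced by an ambient isotopy. For instance, if $\varphi \sim \varphi'$, then an ambient isotopy preserving $A$ carries $\varphi(B)$ to $\varphi'(B)$.

\subsection{Finger moves and Whitney moves}

We recall the local model; see \cite[Chapter 1]{fq}. In $\mathbb{R}^4$ with coordinates $(x,y,w,z)$, consider the plane and the graph
\[
T = \{ w = z = 0 \}, \qquad S_u = \{ y = 0, \; z = u(x,w) \}.
\]
Their intersection points correspond to the zeros of $u( \, \cdot \, , 0)$, and the transverse ones to the simple zeros. Call a compactly supported diffeomorphism {\em vertical} if it changes only the coordinate $z$. A compactly supported deformation of $u$ is induced by a vertical isotopy. Two vertical diffeomorphisms taking $S_u$ to $S_{u'}$ are joined, by linear interpolation, through diffeomorphisms which do the same.

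Let $\varphi$ be regular. A {\em finger box} of type $(i,j)$ for $\varphi$ is an embedded copy of $[-1,1]^3 \times [-1,2]$ which meets $A_i$ in $T$, meets $\varphi(B_j)$ in the graph $S_1$ of the constant function $1$, and meets no other sphere of $A$ or $\varphi(B)$. Its {\em core} is the arc $\{ x = y = w = 0, \; 0 \le z \le 1 \}$. A {\em finger move} composes $\varphi$ with a vertical diffeomorphism of the box which takes $S_1$ to a graph $S_u$, where $u( \, \cdot \, ,0)$ has exactly two zeros, both simple. The two new intersection points are paired by the {\em Whitney disc}
\[
\{ y = w = 0, \; u(x,0) \le z \le 0 \},
\]
which we also say has type $(i,j)$. The inverse operation is the {\em Whitney move}. Up to the relation $\sim$, a finger move can be performed in any neighbourhood of the core, and a Whitney move in any neighbourhood of the disc.

A {\em Whitney system} for $\varphi$ is a finite set $F$ of pairwise disjoint Whitney discs for $A$ and $\varphi(B)$. We also write $F$ for the union of the discs. Let $\omega_F$ be a diffeomorphism, supported near $F$, which performs all the Whitney moves. Then $\omega_F \varphi$ is regular. Its class under $\sim$ is independent of the choices, and does not change if $F$ is moved by an isotopy preserving $A$ and $\varphi(B)$.

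The next lemma is the standard arrangement of \cite[Section 4]{qui}.

\begin{lemma}\label{lem:order}
Suppose $\tilde f$ is isotopic to the identity. Then there is a regular diffeomorphism $\varphi$ of $V$ with Whitney systems $F$ and $W$ such that
\begin{equation}\label{equ:fw}
\omega_F \varphi \sim id, \qquad \omega_W \varphi \sim \tilde f.
\end{equation}
\end{lemma}
\begin{proof}
A generic isotopy from $id$ to $\tilde f$ gives a finite sequence of finger moves and Whitney moves, separated by paths of regular diffeomorphisms. Boxes and discs can be transported along these paths by isotopy extension.

Suppose a Whitney move is followed by a finger move. Seen from the position between them, both are finger moves. Their cores can be made disjoint by general position, and then the two moves can be performed in the other order. So we may assume that all finger moves come first. Let $\varphi$ be the position reached after the last of them.

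By general position the core of each finger move can be made disjoint from the Whitney discs created by the earlier ones. All these discs then survive to give a Whitney system $F$ for $\varphi$. Reversing time gives $W$ in the same way.
\end{proof}

The discs of $F$ may intersect the discs of $W$. Write $F_{\ge}$ and $F_{<}$ for the sets of discs in $F$ of type $(i,j)$ with $i \ge j$ and $i < j$ respectively. Define $W_{\le}$ and $W_{>}$ similarly.

\section{Setup for the cork theorem}\label{sec:setup}

By a {\em $2$-handlebody} we mean a compact $4$-manifold built from handles of index at most $2$. Equivalently, it is a regular neighbourhood of a finite $2$-complex with smoothly embedded cells.

\begin{definition}
A $2$-handlebody $Q$ in the interior of $X$ is {\em admissible} if $Q$ is connected, $\pi_1(Q)$ is free, $H_2(Q , \mathbb{Z}) = 0$ and $X \setminus Q$ is simply-connected.
\end{definition}

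\begin{theorem}[Localisation theorem]\label{thm:local}
Let $f_1, \dots , f_m$ be diffeomorphisms of $X$ which are stably isotopic to the identity. Then there is an admissible $Q \subset X$ such that each $f_a$ is isotopic to a diffeomorphism supported in $Q$.
\end{theorem}

Theorem \ref{thm:cork} follows from this by handle trading, as in \cite{cfhs,mat,kir}.

\begin{lemma}\label{lem:enlarge}
Let $Y$ be a compact simply-connected $4$-manifold and let $Q$ be a connected $2$-handlebody in its interior, with $\pi_1(Q)$ free. Then $Q$ lies in a simply-connected $2$-handlebody $Q^+$ in the interior of $Y$ such that $H_2(Q , \mathbb{Z}) \to H_2(Q^+ , \mathbb{Z})$ is an isomorphism.
\end{lemma}
\begin{proof}
The complement of $Q$ is connected by general position. So $Y$ has a handle decomposition relative to $Q$ without $0$-handles. Let $Q_1$ be the union of $Q$ and the $1$-handles. Then $\pi_1(Q_1)$ is free, say with basis $x_1, \dots , x_r$. Since $Y$ is simply-connected, each $x_i$ is a product of conjugates of attaching circles of the $2$-handles and their inverses.

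For each $i$, introduce a cancelling pair consisting of a $2$-handle and a $3$-handle. The map $\pi_1(\partial Q_1) \to \pi_1(Q_1)$ is onto, because $Q_1$ is a $2$-handlebody. Hence each conjugating element is represented by a band in $\partial Q_1$. Slide the new $2$-handle over the original ones along these bands, so that its attaching circle represents $x_i$.

Let $Q^+$ be the union of $Q_1$ and these $r$ new $2$-handles. It is simply-connected. The attaching circles form a basis of $H_1(Q_1 , \mathbb{Z})$, so the second homology has not changed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cork}, assuming Theorem \ref{thm:local}]
Apply Lemma \ref{lem:enlarge} to $Q \subset X$ and put $C = Q^+$. This is a simply-connected $2$-handlebody with $H_2(C , \mathbb{Z}) = 0$, so it is contractible.
\end{proof}

\section{Proof of the localisation theorem, first step}\label{sec:step1}

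We begin by reducing Theorem \ref{thm:local} to the case of one diffeomorphism. The following lemma will be used again in Section \ref{sec:choice}.

\begin{lemma}\label{lem:abelian}
Let $K_1, K_2$ be finite $2$-complexes in the interior of a compact $4$-manifold $Y$, each with simply-connected complement. Suppose that $K_1 \cap K_2$ consists of a common subcomplex $K_0$, possibly empty, and finitely many transverse intersection points of $2$-cells. Then after finitely many finger moves of the $2$-cells of $K_2 \setminus K_0$ through those of $K_1 \setminus K_0$, the group $G = \pi_1(Y \setminus (K_1 \cup K_2))$ is abelian.
\end{lemma}
\begin{proof}
A loop in $Y \setminus (K_1 \cup K_2)$ bounds a disc which misses $K_1$ and is transverse to $K_2$. Hence $G$ is generated by based meridians of the $2$-cells of $K_2 \setminus K_0$. As $G$ is finitely generated, finitely many such meridians $\beta_1, \dots , \beta_l$ suffice. In the same way $G$ is generated by based meridians $\alpha_1, \dots , \alpha_k$ of the $2$-cells of $K_1 \setminus K_0$.

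The basing paths of $\alpha_s$ and $\beta_t$ together give an arc between two $2$-cells. A finger move along this arc replaces $G$ by its quotient by the relation $[\alpha_s , \beta_t] = 1$ \cite{cas}, \cite[\S 1.5]{fq}. Perform these moves along disjoint arcs for all $s$ and $t$. In the resulting group one generating set commutes with another, so the group is abelian.
\end{proof}

\begin{lemma}\label{lem:union}
If Theorem \ref{thm:local} holds for $m = 1$, then it holds for all $m$.
\end{lemma}
\begin{proof}
By induction, suppose that $f_1, \dots , f_{m-1}$ are supported in an admissible $Q_1$ and that $f_m$ is supported in an admissible $Q_2$. Let $Q_1, Q_2$ be regular neighbourhoods of $2$-complexes $K_1, K_2$. Conjugating by an isotopy does not change the isotopy class of a diffeomorphism. So we may move $K_2$ by any ambient isotopy, and then shrink the supports into arbitrarily small neighbourhoods of $K_1$ and $K_2$.

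Put $K_1$ and $K_2$ in general position and apply Lemma \ref{lem:abelian}. Let $K$ be their union, together with a connecting arc if they are disjoint. Then $K$ is homotopy equivalent to the wedge of $K_1$, $K_2$ and some circles. Thus $\pi_1(K)$ is free and $H_2(K , \mathbb{Z}) = 0$. By duality
\[
H_2(X , X \setminus K ; \mathbb{Z}) \cong H^2(K , \mathbb{Z}) = 0,
\]
so $H_1(X \setminus K , \mathbb{Z}) = 0$. Since $\pi_1(X \setminus K)$ is abelian, it is trivial. A regular neighbourhood of $K$ is the required $Q$.
\end{proof}

From now until the end of Section \ref{sec:completion}, we fix one diffeomorphism $f$ such that $\tilde f$ is isotopic to the identity of $V$.

\section{Triangular position}\label{sec:triangular}

\begin{definition}
A diffeomorphism $\varphi$ of $V$ is {\em upper triangular} if
\begin{itemize}
\item[(i)]{$A_i \cap \varphi(B_i)$ is a single transverse point for every $i$, and}
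\item[(ii)]{$A_i \cap \varphi(B_j)$ is empty for $i > j$.}
\end{itemize}
No condition, not even transversality, is imposed for $i < j$. It is {\em lower triangular} if the same holds with the inequalities reversed.
\end{definition}

In this section $Z \subset X$ is a compact submanifold of codimension zero which contains a neighbourhood of $\partial X$. Embeddings of $Z$ into $V$ or $X$, and isotopies of them, are assumed to be the identity near $\partial X$. We write $\simeq$ for isotopy of embeddings into $X$.

\begin{lemma}\label{lem:triangular}
Let $\{ \varphi_t \}_{t \in [0,1]}$ be a path of diffeomorphisms of $V$ with $\varphi_0 = id$. Suppose that either all the $\varphi_t$ are upper triangular, or all are lower triangular. Let $e : Z \to V$ be an embedding whose image misses $A \cup \varphi_1(B)$. Then
\[
J_A \circ e \; \simeq \; J_B \circ \varphi_1^{-1} \circ e.
\]
\end{lemma}

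It is important that $e(Z)$ need not miss $\varphi_t(B)$ for $t < 1$.

\begin{proof}
Reversing the numbering of the summands exchanges the two cases and does not change $J_A$ or $J_B$. So assume that the $\varphi_t$ are upper triangular.

For $1 \le k \le n$, consider the moving union of spheres
\[
\varphi_t(B_1) \cup \dots \cup \varphi_t(B_k) \cup A_k \cup \dots \cup A_n.
\]
If $i \ge k \ge j$, then $A_i$ and $\varphi_t(B_j)$ are disjoint unless $i = j = k$. So for every $t$ the only singularity of this union is the transverse double point $A_k \cap \varphi_t(B_k)$. By isotopy extension there is an ambient isotopy $\psi^k_t$ of $V$, starting at the identity, such that
\begin{equation}\label{equ:psi}
\psi^k_t(B_j) = \varphi_t(B_j) \; \text{ for } j \le k, \qquad \psi^k_t(A_i) = A_i \; \text{ for } i \ge k.
\end{equation}
Put $\psi^0_t = id$ and $\psi^{n+1}_t = \varphi_t$. Then (\ref{equ:psi}) holds for $0 \le k \le n+1$. Define
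\[
e_k = (\psi^k_1)^{-1} \circ e, \qquad 0 \le k \le n+1.
\]
By (\ref{equ:psi}), the image of $e_k$ misses $B_j$ for $j \le k$ and misses $A_i$ for $i \ge k$.

First let $0 \le k \le n$. The isotopy $(\psi^{k+1}_t)^{-1} \circ \psi^k_t$ preserves $\Sigma_k$, by (\ref{equ:psi}). Composing it with $e_k$ gives an isotopy from $e_k$ to $e_{k+1}$ inside $V \setminus \Sigma_k$. Therefore
\begin{equation}\label{equ:stepa}
J_k \circ e_k \simeq J_k \circ e_{k+1}.
\end{equation}

Next let $1 \le k \le n$. The image of $e_k$ misses both $\Sigma_{k-1}$ and $\Sigma_k$, and in particular it misses $A_k \cup B_k$. Since $N_k \setminus (A_k \cup B_k)$ is a collar on $\partial N_k$, we can push $e_k(Z)$ out of $N_k$ by an isotopy in the complement of $\Sigma_{k-1} \cup \Sigma_k$. The maps $J_{k-1}$ and $J_k$ agree outside $N_k$. Therefore
\begin{equation}\label{equ:stepb}
J_{k-1} \circ e_k \simeq J_k \circ e_k.
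\end{equation}

Applying (\ref{equ:stepa}) and (\ref{equ:stepb}) alternately gives $J_0 \circ e_0 \simeq J_n \circ e_{n+1}$, which is the assertion.
\end{proof}

Now let $(\varphi , F , W)$ satisfy (\ref{equ:fw}), and define
\begin{equation}\label{equ:k}
K = A \cup \varphi(B) \cup F_{\ge} \cup W_{\le} \subset V.
\end{equation}

\begin{proposition}\label{prop:support}
If $Z \subset J_A(V \setminus K)$, then $f$ is isotopic to a diffeomorphism which is the identity on $Z$.
\end{proposition}
\begin{proof}
Let $e : Z \to V \setminus K$ be the restriction of $J_A^{-1}$. Choose $\omega_{F_{\ge}}$ and $\omega_{W_{\le}}$ with supports disjoint from $e(Z)$.

Put $\varphi' = \omega_{F_{\ge}} \varphi$. The Whitney moves along $F_<$ give a path from $\varphi'$ to $\omega_F \varphi$, along which $A_i \cap \varphi'(B_j)$ changes only for $i < j$. By (\ref{equ:fw}) this continues as a path of regular diffeomorphisms ending at the identity. Hence $\varphi'$ is joined to the identity through upper triangular diffeomorphisms. Since $\omega_{F_{\ge}}$ is the identity near $e(Z)$, the image of $e$ misses $A \cup \varphi'(B)$, and $(\varphi')^{-1} \circ e = \varphi^{-1} \circ e$. Lemma \ref{lem:triangular} gives
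\begin{equation}\label{equ:start}
J_A \circ e \simeq J_B \circ \varphi^{-1} \circ e.
\end{equation}

Put $\varphi'' = \omega_{W_{\le}} \varphi \tilde f^{-1}$. Because $\tilde f(B) = B$, we have $\omega_W \varphi \tilde f^{-1} \sim id$. Using the Whitney moves along $W_>$, we see as before that $\varphi''$ is joined to the identity through lower triangular diffeomorphisms. The image of $e$ misses $A \cup \varphi''(B)$, and $(\varphi'')^{-1} \circ e = \tilde f \circ \varphi^{-1} \circ e$. Lemma \ref{lem:triangular} and (\ref{equ:jf}) give
\begin{equation}\label{equ:end}
J_A \circ e \simeq J_B \circ \tilde f \circ \varphi^{-1} \circ e = f \circ J_B \circ \varphi^{-1} \circ e.
\end{equation}

By (\ref{equ:start}) and (\ref{equ:end}) we have $J_A \circ e \simeq f \circ J_A \circ e$. But $J_A \circ e$ is the inclusion of $Z$. So $f|_Z$ is isotopic to the inclusion, and the result follows by isotopy extension.
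\end{proof}

\section{Choosing the Whitney systems}\label{sec:choice}

Proposition \ref{prop:support} holds for any triple satisfying (\ref{equ:fw}). We now adjust $F$ and $W$ so that $K$ and its complement are as simple as possible.

\subsection{The diagonal intersections}

For each $i$, let $\Gamma_i$ be the graph whose vertices are the points of $A_i \cap \varphi(B_i)$, and which has an edge for each disc of type $(i,i)$ in $F$ and in $W$, joining the two points that it pairs. Each of $F$ and $W$ pairs all the vertices but one. Hence $\Gamma_i$ is the disjoint union of some cycles and one path, which may be a single vertex. The vertex not paired by $F$ is an end of the path. We will remove the cycles.

\begin{lemma}\label{lem:switch}
Let $D \in F$ have type $(i,i)$, and let $p$ be the point of $A_i \cap \varphi(B_i)$ not paired by $F$. Then there is a Whitney disc $D'$, pairing $p$ with one of the two corners of $D$, such that $F' = (F \setminus \{ D \}) \cup \{ D' \}$ is a Whitney system and $\omega_{F'} \varphi \sim \omega_F \varphi$.
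\end{lemma}
\begin{proof}
Put $\varphi_0 = \omega_F \varphi$. Then $\varphi$ is obtained from $\varphi_0$ by finger moves in disjoint boxes, one for each disc of $F$. Let $R$ be the box of $D$ and let $U$ be the union of the other boxes. Since $\varphi_0 \sim id$, we have $A_i \cap \varphi_0(B_i) = \{ p \}$, and $V \setminus (A \cup \varphi_0(B))$ is simply-connected. It remains simply-connected when $U$ is removed, because $U$ is a regular neighbourhood of a union of arcs.

We claim that any two finger boxes of type $(i,i)$ for $\varphi_0$ which miss $U$ are related by an ambient isotopy preserving $A$ and $\varphi_0(B)$ and fixing $U$, up to reflecting the coordinates $x,y,w$. This is the usual fact that a finger move depends only on the homotopy class of its arc \cite[\S 1.5]{fq}. To see it, note that a box is determined up to such an isotopy by its core and the normal frame $(\partial_x , \partial_y , \partial_w)$ along the core. Any two cores are homotopic by simple connectivity, and hence isotopic. The frame is constrained only in that $\partial_y$ is prescribed up to sign at one end, and $\partial_w$ at the other. Since $\pi_1(SO(2)) \to \pi_1(SO(3))$ is onto, the frame is determined up to homotopy by these two signs and its orientation. The reflections realise all eight possibilities. This proves the claim.

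Choose a small chart $O \cong \mathbb{R}^4$ about $p$, disjoint from $U$, in which $A$ is $T$ and $\varphi_0(B)$ is $S_u$. We can arrange that $u$ depends only on $x$, that it has a single zero, which is simple and lies at $x = -3$, and that $u = 1$ for $x \ge -2$. Then $[-1,1]^3 \times [-1,2] \subset O$ is a finger box. By the claim we may move the chart so that this box is $R$.

In this chart $\varphi(B)$ is a graph $S_v$, where $v( \, \cdot \, , 0)$ has exactly three zeros, all simple. In order, they correspond to $p$ and the two corners $q, r$ of $D$. In the plane $\{ y = w = 0 \}$, the disc $D$ is the bigon between $q$ and $r$. Let $D'$ be the bigon between $p$ and $q$. It is a Whitney disc lying in $O$, so it misses the other discs of $F$.

The Whitney moves along $D$ and along $D'$ can both be taken vertical. Each replaces $v$ by a function which agrees with $v$ outside a compact set and has exactly one zero on $\{ w = 0 \}$, this zero being simple. Any two such functions are joined by a path of such functions: slide one zero to the other and then interpolate linearly. Therefore $\omega_{F'} \varphi \sim \omega_F \varphi$.
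\end{proof}

\begin{corollary}\label{cor:path}
We may assume that every $\Gamma_i$ is a path.
\end{corollary}
\begin{proof}
Every cycle of $\Gamma_i$ contains a disc $D \in F$. Replacing $D$ by $D'$ opens this cycle and attaches it to the path at $p$. The number of cycles drops by one, and (\ref{equ:fw}) still holds.
\end{proof}

\subsection{The homotopy type of $K$ and of its complement}

Move $W$ by a small isotopy preserving $A$ and $\varphi(B)$, so that it is in general position with $F$. Then the interiors of the discs of $F$ and $W$ meet transversally in finitely many points. Their boundaries meet only at common corners and at finitely many transverse crossings on the spheres. In particular the set $K$ in (\ref{equ:k}) is a finite $2$-complex.

\begin{lemma}\label{lem:k}
Each component of $K$ has free fundamental group, and $H_2(K , \mathbb{Z})$ is free abelian with basis the $2n$ spheres $A_i$, $\varphi(B_j)$.
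\end{lemma}
\begin{proof}
Let $\Lambda$ be the graph with a vertex for each of the $2n$ spheres and an edge for each point of $A \cap \varphi(B)$. Then $A \cup \varphi(B)$ is homotopy equivalent to $\Lambda$ with a $2$-sphere attached at each vertex. The boundary of a Whitney disc is homotopic to the circuit formed by the two edges which it pairs. So, up to homotopy, attaching the discs of $F_{\ge}$ and $W_{\le}$ attaches bigons to $\Lambda$.

Consider the auxiliary graph whose vertices are the points of $A \cap \varphi(B)$ and whose edges are the discs of $F_{\ge}$ and $W_{\le}$. On $A_i \cap \varphi(B_j)$ with $i \neq j$, only one of the two systems contributes, so we get a disjoint union of edges. On $A_i \cap \varphi(B_i)$ we get the path $\Gamma_i$. Hence the auxiliary graph is a forest. A leaf of this forest is a free edge of the corresponding bigon. Removing leaves one at a time, we see that the union of $\Lambda$ and the bigons collapses to a graph.

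Finally, $K$ is obtained by identifying finitely many pairs of points in the interiors of the discs. Up to homotopy this attaches $1$-cells. So $K$ is homotopy equivalent to a graph with the $2n$ spheres attached at points.
\end{proof}

\begin{lemma}\label{lem:complement}
After an isotopy of $W$ supported away from $A \cup \varphi(B)$, we may also assume that $V \setminus K$ is simply-connected.
\end{lemma}
\begin{proof}
Put $K_0 = A \cup \varphi(B)$, $K_1 = K_0 \cup F_{\ge}$ and $K_2 = K_0 \cup W_{\le}$. A regular neighbourhood of a Whitney disc is also, after the Whitney move, a regular neighbourhood of the core of the reverse finger move. So $V \setminus (K_0 \cup F)$ is homotopy equivalent to the complement of $A \cup \omega_F \varphi(B)$ and some arcs. This is simply-connected by (\ref{equ:fw}). By general position every loop in $V \setminus K_1$ can be pushed off $F_<$, so $V \setminus K_1$ is simply-connected. The same argument applies to $V \setminus K_2$, since $\tilde f(B) = B$.

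Apply Lemma \ref{lem:abelian}, choosing the arcs to miss the interiors of all the discs of $F$ and $W$. This moves $W$ by an isotopy supported away from $K_0$, so (\ref{equ:fw}), Corollary \ref{cor:path} and Lemma \ref{lem:k} continue to hold. Now $\pi_1(V \setminus K)$ is abelian.

Since $V$ is simply-connected, $H_1(V \setminus K , \mathbb{Z})$ is the cokernel of
\[
H_2(V , \mathbb{Z}) \to H_2(V , V \setminus K ; \mathbb{Z}) \cong H^2(K , \mathbb{Z}),
\]
which is given by the intersection pairing. By Lemma \ref{lem:k}, the group $H^2(K , \mathbb{Z})$ is dual to the lattice spanned by the $A_i$ and $\varphi(B_j)$. This lattice is unimodular, because $\varphi$ is isotopic to the identity. So the map is onto, and $\pi_1(V \setminus K)$ is trivial.
\end{proof}

\section{Completion of the proof of the localisation theorem}\label{sec:completion}

Choose $F$ and $W$ as in Section \ref{sec:choice}. Add arcs to $K$ to make it connected, and let $P \subset V$ be a regular neighbourhood of the result. Then $\pi_1(P)$ is free, say of rank $r$. Moreover $\chi(P) = 1 - r + 2n$ and $V \setminus P$ is simply-connected. Define
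\[
Q = X \setminus J_A(V \setminus P).
\]
This is the compact submanifold of $X$ obtained from $P$ by surgery on the spheres $A_1, \dots , A_n$. Applying Proposition \ref{prop:support} to $Z = X \setminus int(Q)$, we find that $f$ is isotopic to a diffeomorphism supported in $Q$. It remains to check that $Q$ is admissible.

The complement $X \setminus Q \cong V \setminus P$ is simply-connected. The manifold $P$ is obtained from a tubular neighbourhood of $A$ by attaching handles of index at most $2$. So $Q$ is obtained from $n$ copies of $S^1 \times D^3$ by attaching the same handles. Thus $Q$ is a connected $2$-handlebody.

Next we compute $\pi_1(Q)$. The space $P \setminus A$ is the complement of $n$ circles in $Q$, so $\pi_1(Q) \cong \pi_1(P \setminus A)$. The group $\pi_1(P)$ is the quotient of $\pi_1(P \setminus A)$ by the meridians $\mu_1, \dots , \mu_n$ of the spheres $A_i$. We claim that these meridians are already trivial.

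The Whitney moves along $F_{\ge}$ can be performed inside $P$. They turn $\varphi(B_j)$ into a sphere in $P$ which meets $A_j$ transversally in one point and misses $A_i$ for $i > j$. Removing small discs around its intersections with $A$, we see that $\mu_j$ is a product of conjugates of the $\mu_i^{\pm 1}$ with $i < j$ in $\pi_1(P \setminus A)$. The claim follows by induction on $j$. Hence $\pi_1(Q) \cong \pi_1(P)$ is free of rank $r$.

Finally, $\chi(Q) = \chi(P) - 2n = 1 - r$. Since $Q$ is a $2$-handlebody with $b_1(Q) = r$, the group $H_2(Q , \mathbb{Z})$ is free abelian of rank zero. So $Q$ is admissible. Together with Lemma \ref{lem:union}, this proves Theorem \ref{thm:local}, and hence Theorem \ref{thm:cork}. \qed

\section{Applications of the cork theorem}\label{sec:applications}

In this section $X$ is closed. By Theorem \ref{thm:stable}, our results apply to every element of the Torelli group. Conversely, a diffeomorphism supported in a contractible submanifold acts trivially on homology. So the Torelli group consists exactly of the mapping classes which have a representative with contractible support.

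\subsection{Families over a one-dimensional base}

\begin{proof}[Proof of Corollary \ref{cor:families}]
The base $B$ is homotopy equivalent to a finite wedge of circles. So $E_X$ is determined up to isomorphism by the isotopy classes of its monodromies $f_1, \dots , f_m$ around these circles. By Theorem \ref{thm:cork} we may take the $f_a$ to be supported in a common contractible submanifold $C$. The family built from these representatives has the required form, with $Z = X \setminus int(C)$.
\end{proof}

\subsection{Topological balls}\label{sec:ball}

We use the following results about topological $4$-manifolds.
\begin{itemize}
\item[(1)]{Every integral homology $3$-sphere bounds a compact contractible $4$-manifold, and a compact contractible $4$-manifold with boundary $S^3$ is homeomorphic to $D^4$ \cite{fre,fq}.}
\item[(2)]{Two compact simply-connected oriented $4$-manifolds, bounded by the same oriented integral homology $3$-sphere, are homeomorphic if they have isomorphic intersection forms and equal Kirby-Siebenmann invariants \cite{fre,boy}.}
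\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Let $Q$ be given by Theorem \ref{thm:local} and put $Y = X \setminus int(Q)$. Then $Y$ is simply-connected. Also $H_2(Y , \mathbb{Z}) \to H_2(X , \mathbb{Z})$ is onto, because $H_2(X , Y ; \mathbb{Z}) \cong H^2(Q , \mathbb{Z}) = 0$. So a basis of $H_2(X , \mathbb{Z})$ is represented by immersed spheres in general position in the interior of $Y$. Join them to a base point by arcs and take a regular neighbourhood. This is a connected $2$-handlebody with free fundamental group.

By Lemma \ref{lem:enlarge} it lies in a simply-connected $2$-handlebody $L$ in the interior of $Y$, such that $H_2(L , \mathbb{Z}) \to H_2(X , \mathbb{Z})$ is an isomorphism. The intersection form of $L$ is therefore unimodular, and $\partial L$ is an integral homology sphere.

By (1), choose a contractible $\Delta$ with $\partial \Delta = \partial L$, and put $M = L \cup \overline{\Delta}$. The manifolds $L$ and $M \# \Delta$ have the same boundary and intersection form. They have the same Kirby-Siebenmann invariant, since this invariant is additive and takes values in $\mathbb{Z}_2$. By (2) they are homeomorphic. Hence the interior of $L$ contains a bicollared $3$-sphere which bounds a simply-connected region of $L$ carrying all of $H_2(X , \mathbb{Z})$.

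Let $\Omega$ be the closure of the other side of this sphere in $X$. It contains $Q$ in its interior. It is simply-connected by van Kampen's theorem and acyclic by the Mayer-Vietoris sequence. So $\Omega$ is homeomorphic to $D^4$ by (1).
\end{proof}

The Alexander trick in $\Omega$ now gives the following known result.

\begin{corollary}[Perron \cite{per}, Quinn \cite{qui}]
An orientation preserving diffeomorphism of a closed simply-connected smooth $4$-manifold which acts trivially on homology is topologically isotopic to the identity.
\end{corollary}

\begin{remark}
Quinn's proof of this statement used a disc replacement criterion, and a gap at that point was repaired in \cite{gghkp}. The argument above takes the smooth Theorem \ref{thm:stable} as input. After that, the only topological ingredients are (1), (2) and the Alexander trick, and no topological pseudo-isotopy theory is required. We do not reprove the version for homeomorphisms.
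\end{remark}

\subsection{The Dehn twist on $K3 \# K3$}\label{sec:dehn}

\begin{proof}[Proof of Corollary \ref{cor:dehn}]
The Dehn twist $\delta$ acts trivially on homology. The first assertion therefore follows from Theorem \ref{thm:cork}. By Theorem \ref{thm:ball}, we can also isotope $\delta$ to have compact support in an open set $R$ homeomorphic to $\mathbb{R}^4$.

Suppose that $R$ were diffeomorphic to $\mathbb{R}^4$. Then $\delta$ would be isotopic to a diffeomorphism supported in a smooth ball, that is, to $id \# h$ for a diffeomorphism $h$ of $S^4$. The non-equivariant families Bauer-Furuta invariant of $h$ is zero, by Lin and Mukherjee \cite{lm}. By the connected sum formula of \cite{km}, the invariant of $id \# h$ is then zero for one of the two spin structures on its mapping torus. But Kronheimer and Mrowka \cite{km} showed that the invariant of $\delta$ is non-zero for both. This is a contradiction.
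\end{proof}

\begin{remark}
This example shows that $C$ in Theorem \ref{thm:cork} and $\Omega$ in Theorem \ref{thm:ball} cannot in general be taken to be smooth balls. Our proof gives no bound on the complexity of $C$ in terms of $X$ alone, since $C$ depends on the chosen stable isotopies. It also uses simple connectivity in an essential way, in Lemmas \ref{lem:enlarge} and \ref{lem:switch}, although not in Section \ref{sec:triangular}.
\end{remark}

\end{document}
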